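\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\mb}{\mathbf}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\rg}{\operatorname{rg}}

\title{Stable blow-up of wave maps along spacelike submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study wave maps from $\R^{1+d}$ into $\Sp^n$, $d\ge n\ge3$, without symmetry assumptions. For $d=n$, Donninger and Moscatelli proved that the explicit self-similar solution is stable. For $d>n$ this solution is singular on a plane of dimension $d-n$, and we prove that it is still stable. Every nearby solution blows up on a $C^\infty$ spacelike submanifold of dimension $d-n$, and at each point of it converges to a Lorentz transform of the profile. Up to scaling and a small deformation, every closed framed submanifold is the singular set for an open set of data. We also show that the blow-up survives arbitrary small perturbations of the metric on the sphere, which is new even for $d=n$.

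The proof builds on two ideas of Ghoul, Liu and Masmoudi: dissipativity modulo compact operators for derivative nonlinearities, and the use of a Lorentz frame in which the profile is constant along spatial directions. The spectral theorem for $d=n$ is used as an input.
\end{abstract}

\section{Introduction}

We consider the wave maps equation
\begin{equation}\label{wm}
\partial^\mu\partial_\mu U+(\partial^\mu U\cdot\partial_\mu U)\,U=0,\qquad U:\R^{1+d}\to\Sp^n\subset\R^{n+1},
\end{equation}
with signature $(-,+,\dots,+)$. For $n=3$ this is the $SU(2)$ sigma model. The equation is energy supercritical when $d\ge3$. Throughout, $d\ge n\ge3$, $m=d-n$ and $x=(x',z)\in\R^n\times\R^m$. The map
\begin{equation}\label{Ustar}
U_*(t,x)=\frac{\big(-2\sqrt{n-2}\;t\,x',\ (n-2)t^2-|x'|^2\big)}{(n-2)t^2+|x'|^2}
\end{equation}
solves \eqref{wm} away from the plane $\Pi=\{t=0,\ x'=0\}$. It is due to Shatah \cite{Sha} and Turok and Spergel \cite{TS} for $n=3$, and to Bizo\'n and Biernat \cite{BB} for $n\ge4$.

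When $m=0$ the singularity is a point, and it is stable under general perturbations \cite{DM2}. When $m\ge1$, a perturbation that depends on $z$ could bend the singular plane, break it up, or remove it. To our knowledge, no open set of blow-up data was known for \eqref{wm} with $d>n$. None was known for a general perturbation of the round metric either. This paper provides such sets in both cases and, for the round sphere, determines the singular set.

\subsection{Main results}

We write $U[t]=(U(t,\cdot),\partial_tU(t,\cdot))$ and pose data at $t=-1$. By \emph{data} we mean a smooth pair $(F,G)$ on $\R^d$ with $|F|=1$ and $F\cdot G=0$. Let $\cH^k=H^{k+1}(B)\times H^k(B)$, where $B\subset\R^d$ is the ball of radius $2$ about the origin. Rotations of the sphere and Lorentz transformations generate a family
\[
U_a=O_a\,U_*\circ\Lambda_a,\qquad a\in\R^{n_*},\qquad n_*=\tfrac{n(n+3)}2+m(n+1),
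\]
defined in Section \ref{ss:family}. In the three theorems below, $k$ is any integer larger than some $k_0(d,n)$, and constants may depend on $d,n,k$.

\begin{thm}[Stability and smoothness of the singular set]\label{thm1}
There are $\delta,\epsilon_0,C>0$ with the following property. Suppose that
\[
\epsilon:=\|U[-1]-U_*[-1]\|_{C^{k+3}(\R^d)}\le\epsilon_0 .
\]
Then there is a $C^\infty$ map $(T,X,a):\R^m\to\R\times\R^n\times\R^{n_*}$, of $C^1$ norm at most $C\epsilon$, such that the following holds for $p(z)=(T(z),X(z),z)$ and the spacelike submanifold $\Gamma=p(\R^m)$.
\begin{enumerate}[1)]
\item The solution $U$ exists and is smooth on
\[
\Omega=\big\{-1\le t\le1,\ \ t\le T(z)+\tfrac12|x'-X(z)|\big\}\setminus\Gamma .
\]
\item For all $z\in\R^m$ and $0<\sigma\le1+T(z)$,
\begin{equation}\label{conv}
\big\|U(p(z)+\sigma\,\cdot)[-1]-U_{a(z)}[-1]\big\|_{\cH^k}\le C\epsilon\,\sigma^\delta .
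\end{equation}
In particular $|\partial U|\simeq\sigma^{-1}$ at the points $p(z)+\sigma(-1,y)$, $y\in B$. Thus $U$ blows up at every point of $\Gamma$.
\item At the same points, $|\partial_eU|\le C\epsilon$ for every unit vector $e$ tangent to $\Gamma$ at $p(z)$. The tangent space of $\Gamma$ at $p(z)$ is the singular plane $\Lambda_{a(z)}^{-1}\Pi$ of $U_{a(z)}$.
\item If $m\ge1$, then for a nonempty $C^{k+3}$-open set of such data, $T$ attains its infimum at exactly one point. For these data the first singularity is a single point.
\end{enumerate}
\end{thm}

The data in Theorem \ref{thm1} have infinite energy. The next result covers data that are constant outside a compact set.

\begin{thm}[Closed singular sets]\label{thm2}
Let $M\subset\R^d$ be a nonempty closed submanifold of dimension $m$ with an orthonormal normal frame $\nu_1,\dots,\nu_n$. There is $\epsilon_1>0$, and for each large $R$ there are data $\mb U_R$, equal to a constant map with zero velocity outside a compact set, with the following property. If $\epsilon:=\|U[-1]-\mb U_R\|_{C^{k+3}(\R^d)}\le\epsilon_1$, then there is a $C^\infty$ spacelike submanifold
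\[
\Gamma=\Big\{\Big(T(z),\ z+\sum_iX_i(z)\nu_i(z/R)\Big):z\in RM\Big\},\qquad \|(T,X)\|_{C^1}\lesssim\epsilon+R^{-1/2},
\]
such that $U$ is smooth on $\{-1\le t\le\min T\}\setminus\Gamma$. At every point of $\Gamma$, statements 2) and 3) of Theorem \ref{thm1} hold in Euclidean coordinates adapted to the frame.
\end{thm}

\begin{remark}[Topology]
By the Pontryagin--Thom construction \cite{Mil}, the maps in $\mb U_R$ represent every class of $\pi_d(\Sp^n)$ as $(M,\nu)$ varies. So each homotopy class contains an open set of finite-energy data that blow up. For example, the $SU(2)$ sigma model in $\R^{1+4}$ has stable blow-up along a closed curve of any knot-free or linked shape $M$ that one prescribes, after rescaling and a small deformation.
\end{remark}

Our last result concerns wave maps into $(\Sp^n,g)$ for a metric $g$ near the round metric $g_0$. No symmetry of $g$ is assumed. Let $J^-(p)$ denote the closed past light cone of $p$.

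\begin{thm}[Perturbed targets]\label{thm3}
For each $\eta>0$ there are $\epsilon,C>0$ with the following property. Let $g$ be a smooth metric with $\|g-g_0\|_{C^{k+3}}\le\epsilon^2$, and let $\|U[-1]-U_*[-1]\|_{\cH^k}\le\epsilon$. Then there is a point $p$ with $|p|\le\eta$ such that the wave map $U$ into $(\Sp^n,g)$ is smooth on $(J^-(p)\setminus\{p\})\cap\{t\ge-1\}$, and on this set
\begin{equation}\label{rate}
C^{-1}|q-p|^{-1+\eta}\le|\partial U(q)|\le C|q-p|^{-1-\eta}.
\end{equation}
\end{thm}

\begin{remark}[Examples]
Theorem \ref{thm3} applies to all nearly round ellipsoids and Berger spheres. Its hypothesis involves the data on $B$ only, so they may be constant outside a compact set.
\end{remark}

\begin{remark}[Scope]
We prove nothing for $n=2$ or $d<n$, and we do not claim that this blow-up is generic. It matters that the profile fills the target. If $\Sp^3$ is viewed as the equator of $\Sp^4$, normal perturbations of $U_*$ solve $\partial^\mu\partial_\mu w+(\partial^\mu U_*\cdot\partial_\mu U_*)w=0$, which has the growing solution $(t^2+|x'|^2)^{-1}$.
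\end{remark}

\subsection{Related work}

For $d=n$, numerical experiments \cite{BCT,BB} indicate that $U_*$ describes generic corotational blow-up. Its stability in the corotational class was proved in \cite{Don,CDX,CDG,Glo}, among other works. Mode stability without symmetry is due to Weissenbacher, Koch and Donninger \cite{WKD} for $n=3$, and to Donninger and Moscatelli \cite{DM1} for $n\ge4$. The nonlinear theorem \cite{DM2} is the closest earlier result; it corresponds to statement 2) of Theorem \ref{thm1} with $m=0$. Donninger, Sch\"orkhuber and Wittenstein \cite{DSW} treated perturbed spheres for $d=n$, with rotationally symmetric metrics and corotational data. Theorem \ref{thm3} removes all three restrictions, but gives less information on the profile.

For power nonlinearities, ODE blow-up takes place on a hypersurface. Its regularity was studied by Caffarelli and Friedman \cite{CF}, by Merle and Zaag \cite{MZ}, and recently by Kadar and Li \cite{KL}. See \cite{Ost} for stability in a light cone, and \cite{KK} for the exterior of an isolated singularity. In our setting the singular set has codimension $n+1$ in spacetime and the profile is not an ODE solution. For the heat equation, Merle, Rapha\"el and Szeftel \cite{MRS} lifted a self-similar profile to one more dimension, with stability of finite codimension.

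Our method starts from the work of Ghoul, Liu and Masmoudi \cite{GLM} on $u_{tt}-u_{xx}=u_x^2$. Adapting \cite{MRRS}, they showed that a first-order perturbation of the wave operator is dissipative at high regularity modulo a compact operator. This idea is also used in \cite{DM2}. They solved their eigenvalue problem in a Lorentz frame where the profile does not depend on the space variable. Here the profile is constant along $m$ of the $d$ spatial directions, and we use these directions in the same spirit.

\subsection{Outline of the proof}

There are four obstacles.
\begin{enumerate}
\item \textbf{Derivatives in the nonlinearity} $\Longrightarrow$ \emph{the linearization is not a compact perturbation}. We use the decomposition of \cite{GLM}. The essential growth bound then gives decay, so no resolvent estimate is needed.
\item \textbf{A cylindrical profile} $\Longrightarrow$ \emph{the eigenvalue problem on the ball does not separate}. However, $\partial_z$ maps modes with eigenvalue $\lambda$ to modes with eigenvalue $\lambda+1$. This reduces the count of unstable modes to dimension $n$. The only new ones come from Lorentz transformations that tilt $\Pi$.
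\item \textbf{An unknown singular set} $\Longrightarrow$ \emph{finitely many parameters do not describe the solution}. We do not modulate the set. In a single cone we construct a smooth stable manifold of codimension $n+1$. We then define $\Gamma$ as the set of vertices for which the rescaled data lie on this manifold. The implicit function theorem shows that $\Gamma$ is smooth.
\item \textbf{No symmetry of the target} $\Longrightarrow$ \emph{no family of profiles to converge to}. For Theorem \ref{thm3} we change the Lorentz frame at every scale, as in improvement-of-flatness arguments. The frame may drift, but much more slowly than the scale shrinks.
\end{enumerate}

\subsection{Structure of the paper}
Section \ref{s2} introduces the self-similar variables. Section \ref{s3} proves mode stability. Sections \ref{s4} and \ref{s5} give the linear decay estimate. Theorems \ref{thm1} and \ref{thm2} are proved in Section \ref{s6}, and Theorem \ref{thm3} in Section \ref{s7}. The appendix contains a finite-time stability lemma.

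\subsection{Notation}
Pairs of functions, and operators on them, are in boldface. We write $B_r$ for balls in $\R^d$ and $B_1^n$ for the unit ball of $\R^n$. The coordinates of a spacetime point $q$ are $t(q)$ and $x(q)$, and $|q|$ is its Euclidean norm. Norms of tensors on $\Sp^n$ are taken with respect to $g_0$, so they are rotation invariant. The space $\cH^k$ is complex in Sections \ref{s3}--\ref{s5} and real afterwards. We refer to \cite{EN} for semigroup theory.

\section{The blow-up solutions in self-similar variables}\label{s2}

\subsection{The maximal development}
For given data, consider the relatively open subsets of $\{t\ge-1\}$ that carry a smooth solution and contain $J^-(q)\cap\{t\ge-1\}$ whenever they contain $q$. By finite speed of propagation these solutions agree on overlaps. They define one smooth solution $U$ on the union $\cD$ of these sets.

We use two standard facts from the local theory \cite{SS}. A solution with smooth data stays smooth as long as it is bounded in $C^1$. Also, one may restart the evolution from a flat spacelike disc in $\cD$, and the resulting development of that disc continues $U$ within $\cD$.

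\subsection{Self-similar variables}
In the stereographic chart $u=(U_1,\dots,U_n)/(1+U_{n+1})$, equation \eqref{wm} reads
\begin{equation}\label{chart}
\partial_t^2u-\Delta u=Q(u)(\partial^\mu u,\partial_\mu u),\qquad Q(u)(h,h)=\frac{2|h|^2u-4(u\cdot h)h}{1+|u|^2}.
\end{equation}
For $t<0$ the profile is $u_*=\gamma x'/(-t)$, where $\gamma=(n-2)^{-1/2}$. Put
\[
s=-\log(-t),\qquad y=(\xi,\zeta)=\frac{(x',z)}{-t}\in B,\qquad \mb v(s)=\big(u,\,-t\,\partial_tu\big).
\]
Then \eqref{chart} becomes
\begin{equation}\label{sys}
\partial_s\mb v=\mb L_0\mb v+\mb F(\mb v),\qquad
\mb L_0\mb v=\begin{pmatrix}v_2-y\cdot\nabla v_1\\ \Delta v_1-v_2-y\cdot\nabla v_2\end{pmatrix},
\end{equation}
where $\mb F(\mb v)=\big(0,\ \sum_jQ(v_1)(\partial_jv_1,\partial_jv_1)-Q(v_1)(v_2,v_2)\big)$. For $k>d/2+1$, the algebra property of $H^k(B)$ shows that $\mb F$ is a smooth map on real $\cH^k$. Each of its derivatives is bounded on bounded sets.

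The profile is the equilibrium $\mb v_*=\gamma(\xi,\xi)$. The linearized operator is $\mb L=\mb L_0+\mb L'$, where
\begin{equation}\label{Lprime}
\mb L'\mb f=D\mb F(\mb v_*)\mb f=\Big(0,\ A_0f_1+\sum_{j=1}^nA_j\partial_{\xi_j}f_1+A_{n+1}f_2\Big).
\end{equation}
The matrices $A_j$ are smooth and depend on $\xi$ only.

In the original variables, $\partial_s\mb f=\mb L\mb f$ is a linear wave equation whose coefficients are smooth for $t<0$ and independent of $z$. The cone $\{|x|\le2|t|,\ -1\le t<0\}$ lies in the domain of dependence of its base. Solving there defines a strongly continuous semigroup $\mb S(s)$ on every $\cH^k$, $k\ge0$. It preserves $C^\infty(\overline B)^2$, which is therefore a core for its generator $\mb L$. We fix an integer $\omega\ge1$ such that
\begin{equation}\label{omega}
\|\mb S(s)\mb f\|_{\cH^0}\lesssim e^{\omega s}\|\mb f\|_{\cH^0}.
\end{equation}

\subsection{The family of profiles}\label{ss:family}
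Consider the following generators: a basis of $\mathfrak{so}(n+1)$ acting on the target, the $d$ Lorentz boosts, and the $nm$ rotations in the planes $(x'_j,z_l)$. There are $n_*$ of them. Let $(O_a,\Lambda_a)$ be the exponential of their linear combination with coefficients $a\in\R^{n_*}$.

For small $a$, the solution $U_a=O_aU_*\circ\Lambda_a$ is homogeneous of degree zero and stays in the chart on the cone. It therefore gives an equilibrium $\mb v_a$ of \eqref{sys}, which depends smoothly on $a$.

\section{Mode stability}\label{s3}

\begin{defn}
A \emph{$\lambda$-mode} in $\cH^k$ is an element $\mb f$ such that $e^{-\lambda s}\mb S(s)\mb f$ is a polynomial in $s$ with coefficients in $\cH^k$. We denote the space of $\lambda$-modes by $E_\lambda$.
\end{defn}

The $\lambda$-modes are exactly the generalized eigenvectors of $\mb L$ with eigenvalue $\lambda$. A nonzero $\lambda$-mode satisfies
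\begin{equation}\label{lower}
\|\mb S(s)\mb f\|_{\cH^0}\gtrsim e^{s\Re\lambda}\qquad\text{for large }s.
\end{equation}

\subsection{Eigenvalues coming from symmetries}\label{ss:sym}
Translations in $t$ and $x'$ give $n+1$ independent eigenvectors with eigenvalue $1$:
\begin{equation}\label{trans}
\mb g_0=\gamma(\xi,2\xi),\qquad\mb g_j=\gamma(e_j,e_j),\quad1\le j\le n.
\end{equation}
The derivatives of $\mb v_a$ at $a=0$ are eigenvectors with eigenvalue $0$. Up to constant factors, their first components are
\[
\Theta\xi,\qquad\tfrac12(1-\gamma^2|\xi|^2)e_j+\gamma^2\xi_j\xi,\qquad\xi_j\xi-e_j,\qquad\zeta_l\xi,\qquad\zeta_le_j,
\]
where $\Theta$ runs through a basis of the antisymmetric matrices. The first two families come from the target, the next two from the boosts, and the last from the mixed rotations. These $n_*$ polynomials are linearly independent.

\subsection{Reduction to dimension $n$}
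We use the following result on the case $m=0$. The mode stability it contains is from \cite{WKD,DM1}, and the statement on the spectrum and the multiplicities is from \cite[Section 2]{DM2}.

\begin{thm}[\cite{WKD,DM1,DM2}]\label{thmDM}
Let $n\ge3$. Consider the operator $\mb L$ with $m=0$ on $H^{k_1+1}(B_1^n;\mathbb C^n)\times H^{k_1}(B_1^n;\mathbb C^n)$, where $k_1=k_1(n)$ is sufficiently large. Its spectrum in $\{\Re\lambda\ge0\}$ consists of the eigenvalues $1$ and $0$. Their algebraic multiplicities are $n+1$ and $n(n+3)/2$.
\end{thm}

We write $E_\lambda^{(n)}$ for the generalized eigenspaces in Theorem \ref{thmDM}. They live on the light cone, whereas our cone is wider. The next lemma shows that this creates no new modes.

\begin{lem}\label{lem:flat}
Let $l>\omega$ and $\Re\lambda\ge0$. A $\lambda$-mode $\mb f\in\cH^l$ that vanishes on $B_1$ is zero.
\end{lem}

\begin{proof}
Let $h=e^{-s}\le\frac12$. Choose a cutoff $\chi_h$ equal to $1$ on $B_{1+h}$, supported in $B_{1+2h}$, with $|\nabla\chi_h|\lesssim h^{-1}$. The past of the ball $\{t=-h,\ |x|\le2h\}$ meets $\{t=-1\}$ in $\overline{B_{1+h}}$. Hence $\mb S(s)\mb f=\mb S(s)(\chi_h\mb f)$.

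Since $\mb f$ vanishes on $B_1$, repeated use of Poincar\'e's inequality along rays gives
\[
h^{-1}\|f_1\|_{L^2(B_{1+2h})}+\|\nabla f_1\|_{L^2(B_{1+2h})}+\|f_2\|_{L^2(B_{1+2h})}\lesssim h^l\|\mb f\|_{\cH^l}.
\]
By \eqref{omega}, $\|\mb S(s)\mb f\|_{\cH^0}\lesssim e^{(\omega-l)s}\to0$. By \eqref{lower}, $\mb f=0$.
\end{proof}

\begin{prop}[Mode stability]\label{prop:mode}
Let $k>2\omega+k_1$ and $\Re\lambda\ge0$. Then $E_\lambda=\{0\}$ unless $\lambda\in\{0,1\}$. The spaces $E_1$ and $E_0$ are spanned by the eigenvectors of Section \ref{ss:sym}.
\end{prop}

\begin{proof}
The linearized wave equation commutes with $\partial_z$. In self-similar variables this says
\begin{equation}\label{shift}
\mb S(s)\,\partial_\zeta^\beta\mb f=e^{|\beta|s}\,\partial_\zeta^\beta\,\mb S(s)\mb f .
\end{equation}
So if $\mb f\in E_\lambda$, then $\partial_\zeta^\beta\mb f$ is a $(\lambda+|\beta|)$-mode in $\cH^{k-|\beta|}$. By \eqref{omega} and \eqref{lower}, it vanishes when $|\beta|=\omega+1$. Define
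\[
E^j=\{\mb f\in E_\lambda:\ \partial_\zeta^\beta\mb f=0\text{ for all }|\beta|=j+1\}.
\]
Then $\{0\}=E^{-1}\subset E^0\subset\dots\subset E^\omega=E_\lambda$.

Let $0\le j\le\omega$, $\mb f\in E^j$ and $|\beta|=j$. The slices $\{\xi=\text{const}\}$ of $B$ are connected, so $\mb g=\partial_\zeta^\beta\mb f$ depends on $\xi$ only. By \eqref{shift}, so does $\mb S(s)\mb g$. The corresponding solution is independent of $z$, and hence solves the linearized equation in dimension $n$.

The ball $B$ contains the product of the unit balls of $\R^n$ and $\R^m$, and $k-j\ge k_1$. Therefore $\mb g|_{B_1^n}$ lies in the space of Theorem \ref{thmDM} and belongs to $E^{(n)}_{\lambda+j}$. If this restriction is zero, then $\mb g$ vanishes on $B_1$. Since $k-j>\omega$, Lemma \ref{lem:flat} then gives $\mb g=0$. Thus the linear map
\[
E^j\to\bigoplus_{|\beta|=j}E^{(n)}_{\lambda+j},\qquad\mb f\mapsto\big(\partial_\zeta^\beta\mb f|_{B_1^n}\big)_{|\beta|=j},
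\]
has kernel $E^{j-1}$. Summing over $j$, we get
\[
\dim E_\lambda\le\sum_{\beta\in\mathbb N_0^m}\dim E^{(n)}_{\lambda+|\beta|}.
\]
By Theorem \ref{thmDM}, the right side is $n+1$ for $\lambda=1$. For $\lambda=0$ it is $\frac{n(n+3)}2+m(n+1)=n_*$. For all other $\lambda$ with $\Re\lambda\ge0$ it is zero. The eigenvectors of Section \ref{ss:sym} attain these bounds.
\end{proof}

\section{Spectral analysis of $\mb L$}\label{s4}

\subsection{Functional setup}
Define
\[
\mathcal E(\mb f,\mb g)=\int_B\nabla f_1\cdot\overline{\nabla g_1}+f_2\cdot\overline{g_2},\qquad
\langle\mb f,\mb g\rangle_k=\sum_{|\beta|=k}\mathcal E(\partial^\beta\mb f,\partial^\beta\mb g)+(\mb f,\mb g)_{L^2}.
\]
The associated norm $\|\cdot\|_k$ is equivalent to that of $\cH^k$. For smooth $\mb f$, integration by parts gives
\begin{equation}\label{free}
\begin{aligned}
\Re\mathcal E(\mb L_0\mb f,\mb f)&=\Big(\frac d2-1\Big)\mathcal E(\mb f,\mb f)-\int_{\partial B}\Big(|\nabla f_1|^2+|f_2|^2-\Re\,\partial_rf_1\cdot\overline{f_2}\Big)\\
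&\le\Big(\frac d2-1\Big)\mathcal E(\mb f,\mb f).
\end{aligned}
\end{equation}

\subsection{Dissipativity modulo a compact operator}
The next argument is that of \cite{GLM,DM2}, applied to our operator.

\begin{prop}\label{prop:diss}
For all large $k$ there is a compact operator $\mb K$ on $\cH^k$ such that $\mb L-\mb K$ generates a semigroup of norm at most $e^{-2s}$.
\end{prop}

\begin{proof}
We have $\partial^\beta\mb L_0=(\mb L_0-|\beta|)\partial^\beta$. Let $|\beta|=k$. When all $k$ derivatives of $\partial^\beta\mb L'\mb f$ fall on $\partial_{\xi_j}f_1$ or $f_2$, the contribution to $\mathcal E(\partial^\beta\mb L'\mb f,\partial^\beta\mb f)$ is at most $C_*\mathcal E(\partial^\beta\mb f,\partial^\beta\mb f)$. Here $C_*=\sum_{j=1}^{n+1}\sup_B|A_j|$ does not depend on $k$. All other terms, and also $(\mb L\mb f,\mb f)_{L^2}$, are bounded by $C_k\|\mb f\|_k\|\mb f\|_{k-1}$. With \eqref{free} we obtain
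\[
\Re\langle\mb L\mb f,\mb f\rangle_k\le\Big(\frac d2-1+C_*-k\Big)\sum_{|\beta|=k}\mathcal E(\partial^\beta\mb f,\partial^\beta\mb f)+C_k\|\mb f\|_k\|\mb f\|_{k-1}.
\]
Take $k\ge C_*+\frac d2+2$ and interpolate $\|\mb f\|_{k-1}$ between $\|\mb f\|_k$ and $\|\mb f\|_{L^2}$. This gives
\[
\Re\langle\mb L\mb f,\mb f\rangle_k\le-2\|\mb f\|_k^2+C_k'\|\mb f\|_{L^2}^2 .
\]
Define $\mb K$ by $\langle\mb K\mb f,\mb g\rangle_k=C_k'(\mb f,\mb g)_{L^2}$. It is compact by Rellich's theorem. The operator $\mb L-\mb K$ is a generator, because $\mb K$ is bounded. Moreover $\mb L-\mb K+2$ is dissipative on a core, hence on its domain.
\end{proof}

From now on we fix $k>d/2+1$ so large that Propositions \ref{prop:mode} and \ref{prop:diss} apply.

\section{Decay of the linearized flow}\label{s5}

\begin{prop}\label{prop:lin}
There are bounded projections $\mb P_1,\mb P_0,\mb P_-$ on $\cH^k$ that are mutually annihilating, sum to the identity, commute with $\mb S(s)$ and preserve real functions. They satisfy $\rg\mb P_1=E_1$ and $\rg\mb P_0=E_0$, and for some $\delta\in(0,1)$,
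\[
\mb S(s)\mb P_1=e^s\mb P_1,\qquad\mb S(s)\mb P_0=\mb P_0,\qquad\|\mb S(s)\mb P_-\|\le Ce^{-2\delta s}.
\]
\end{prop}

\begin{proof}
We use two results from \cite[Proposition IV.2.12 and Corollary IV.2.11]{EN}. First, a compact perturbation of the generator does not change the essential growth bound $\omega_{\rm ess}$. Second, the growth bound of a semigroup is the maximum of $\omega_{\rm ess}$ and the spectral bound; moreover, for $w>\omega_{\rm ess}$, the spectrum in $\{\Re\lambda\ge w\}$ is finite and its spectral projection has finite rank.

By Proposition \ref{prop:diss}, $\mb S$ has $\omega_{\rm ess}\le-2$. So the spectrum of $\mb L$ in $\{\Re\lambda\ge-1\}$ consists of finitely many eigenvalues of finite algebraic multiplicity. By Proposition \ref{prop:mode}, those with $\Re\lambda\ge0$ are $1$ and $0$, and both are semisimple.

Let $\mb P_1$ and $\mb P_0$ be their Riesz projections, and put $\mb P_-=\mb I-\mb P_1-\mb P_0$. They are real because $\mb L$ is. On $\rg\mb P_-$ both the spectral bound and the essential growth bound are negative. Hence so is the growth bound.
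\end{proof}

\section{Nonlinear stability}\label{s6}

\subsection{A smooth stable manifold}
Let $\cX$ be the space of $\mb w\in C([0,\infty),\cH^k)$ with $\|\mb w\|_\cX=\sup_se^{\delta s}\|\mb w(s)\|_k<\infty$. The construction below is the Lyapunov--Perron method. What we need from it is smooth dependence on the data.

\begin{prop}\label{prop:mfd}
On a neighborhood of $\mb v_*$ in $\cH^k$ there are $C^\infty$ maps $\mathfrak b$, $\mathfrak a$, $\mathfrak w$, with values in $E_1$, $\R^{n_*}$, $\cX$ respectively, with the following properties. They vanish at $\mb v_*$, and $D\mathfrak b(\mb v_*)=\mb P_1$. If $\mathfrak b(\mb v)=0$, then the solution of \eqref{sys} with data $\mb v$ exists for all $s\ge0$ and equals
\[
\mb v_{\mathfrak a(\mb v)}+\mathfrak w(\mb v)(s).
\]
\end{prop}

\begin{proof}
The function $\mb v_a+\mb w$ solves \eqref{sys} if and only if
\begin{equation}\label{weq}
\partial_s\mb w=\mb L\mb w+\mb M(a,\mb w)\mb w,\qquad
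\mb M(a,\mb w)=\int_0^1\big(D\mb F(\mb v_a+\theta\mb w)-D\mb F(\mb v_*)\big)\,d\theta .
\end{equation}
Here $\mb M$ is a smooth map into the bounded operators on $\cH^k$, and $\mb M(0,0)=0$. Each of its derivatives is bounded for $(a,\mb w)$ in a fixed small ball. By Taylor's formula, it induces a smooth map from a neighborhood of $0$ in $\R^{n_*}\times\cX$ to the bounded continuous operator-valued functions of $s$. Such functions act on $\cX$ by a bounded bilinear map. Hence $(a,\mb w)\mapsto\mb M(a,\mb w)\mb w$ is smooth with values in $\cX$, and its derivative at the origin is zero.

By Proposition \ref{prop:lin}, the operator
\[
(\mathcal T\mb g)(s)=\int_0^s\mb S(s-\tau)\mb P_-\mb g(\tau)\,d\tau-\int_s^\infty\big(\mb P_0+e^{s-\tau}\mb P_1\big)\mb g(\tau)\,d\tau
\]
is bounded on $\cX$. For small $a$ and small $\mb h\in\rg\mb P_-$, the implicit function theorem gives a solution $\mb w=\mb w(a,\mb h)\in\cX$ of
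\[
\mb w=\mb S(\cdot)\mb h+\mathcal T\big(\mb M(a,\mb w)\mb w\big).
\]
It is smooth in $(a,\mb h)$, with $\mb w(a,0)=0$ and $D_{\mb h}\mb w(0,0)\mb h=\mb S(\cdot)\mb h$. Since $(\mathcal T\mb g)(s)=\mb S(s)(\mathcal T\mb g)(0)+\int_0^s\mb S(s-\tau)\mb g(\tau)\,d\tau$, it is a mild solution of \eqref{weq}.

Now consider the map
\[
\R^{n_*}\times\rg\mb P_-\times E_1\ni(a,\mb h,\mb b)\mapsto\mb v_a+\mb w(a,\mb h)(0)+\mb b\in\cH^k .
\]
Its derivative at the origin sends the three factors isomorphically onto $E_0$, $\rg\mb P_-$ and $E_1$, and it is the identity on the last two. So the map has a smooth local inverse $(\mathfrak a,\mathfrak h,\mathfrak b)$, and $D\mathfrak b(\mb v_*)=\mb P_1$. We put $\mathfrak w=\mb w(\mathfrak a,\mathfrak h)$.
\end{proof}

We shrink the neighborhood so that the derivatives of these maps up to order four are bounded on it.

\subsection{Construction of the singular set}\label{ss:gamma}
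Let the data be as in Theorem \ref{thm1}. For a point $p=(T,X,Z)$ with $|(T,X)|\le r_0$ and $Z\in\R^m$, put $\ell=1+T$ and
\[
\mb v^p(y)=\big(u,\ \ell\,\partial_tu\big)\big(-1,\ (X,Z)+\ell y\big),\qquad y\in B.
\]
These are the data for \eqref{sys} in the self-similar variables with vertex $p$. For the unperturbed solution they are
\[
\mb v_*^p=\gamma\big(X+\ell\xi,\ \ell(X+\ell\xi)\big).
\]
This expression is independent of $Z$ and equals $\mb v_*$ at $(T,X)=0$. Its derivatives there in $T$ and $X_j$ are the vectors $\mb g_0$ and $\mb g_j$ of \eqref{trans}.

Since the data are smooth, $p\mapsto\mb v^p$ is a $C^\infty$ map into $\cH^k$. The difference $\mb v^p-\mb v_*^p$ and its first two derivatives in $p$ are $O(\epsilon)$ in $\cH^k$, uniformly in $Z$. Define
\[
\mathcal G(T,X,Z)=\mathfrak b(\mb v^p),\qquad\mathcal G_*(T,X)=\mathfrak b(\mb v_*^p).
\]
Then $\mathcal G_*(0)=0$, and $D\mathcal G_*(0):\R^{1+n}\to E_1$ is an isomorphism. Also $\mathcal G$ is $C^\infty$, and $\|\mathcal G-\mathcal G_*\|_{C^2}\lesssim\epsilon$.

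Fix $r_0$ small, and then $\epsilon_0$ small. By the contraction principle, for each $Z$ the equation $\mathcal G=0$ has exactly one solution $(T(Z),X(Z))$ with $|(T,X)|\le r_0$, and this solution is $O(\epsilon)$. By the implicit function theorem it is $C^\infty$ in $Z$, and its first derivatives are $O(\epsilon)$. This defines $p(Z)$ and $\Gamma$. Set
\[
a(Z)=\mathfrak a(\mb v^{p(Z)}),\qquad\mb w_Z=\mathfrak w(\mb v^{p(Z)}).
\]
Both are $C^\infty$ in $Z$. Since $\mb v^{p(Z)}-\mb v_*$ and its first derivatives in $Z$ are $O(\epsilon)$,
\begin{equation}\label{small}
|a|+|\partial_Za|+\|\mb w_Z\|_\cX+\|\partial_Z\mb w_Z\|_\cX\lesssim\epsilon .
\end{equation}

\subsection{Proof of Theorem \ref{thm1}}

\emph{Statement 2).} By Proposition \ref{prop:mfd}, the solution with data $\mb v^{p(Z)}$ is global in $s$. It is bounded in $C^1$ and has smooth data, so it is smooth. Hence the interior of the cone with vertex $p(Z)$ lies in $\cD$, and
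\begin{equation}\label{repr}
u\big(p(Z)+\ell(Z)e^{-s}(-1,y)\big)=v_{a(Z),1}(y)+w_{Z,1}(s,y).
\end{equation}
The analogous identity holds for the time derivative. With $\sigma=\ell e^{-s}$, estimate \eqref{conv} follows from \eqref{small} after composing with the inverse chart. Since $\nabla_\xi v_{*,1}=\gamma I$, Sobolev embedding gives $|\partial U|\simeq\sigma^{-1}$. In particular $\Gamma\cap\cD=\emptyset$.

\emph{Statement 3).} Differentiate \eqref{repr} in $Z_l$, keeping $(s,y)$ fixed. With $e=\partial_{Z_l}p$ we obtain, using \eqref{small},
\[
\partial_eu+(\partial_{Z_l}T)\,e^{-s}(-1,y)\cdot\partial u=O(\epsilon).
\]
The second term is $O(\epsilon)$ because $e^{-s}|\partial u|\lesssim1$. So $|\partial_eU|\lesssim\epsilon$.

Multiply this bound by $\sigma$ and let $\s igma\to0$ in \eqref{conv}. We find that $\partial_eU_{a(Z)}=0$ on $\{-1\}\times B$. By homogeneity, the same holds on an open set. The derivatives $\partial_tU_*$ and $\partial_{x'_j}U_*$ are linearly independent on every open set, so $e\in\Lambda_{a(Z)}^{-1}\Pi$. This plane and the tangent space of $\Gamma$ both have dimension $m$, so they coincide.

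\emph{Statement 1).} Let $q=(t,x',z)\in\Omega$, and put $\rho=\max\{|t-T(z)|,\ |x'-X(z)|\}>0$. The definition of $\Omega$ gives
\begin{equation}\label{gap}
t-T(z)-|x'-X(z)|\le-\rho/2 .
\end{equation}
For a point $\tilde q=(\tilde t,\tilde x)$, let $\mathcal K(\tilde q)$ be the truncated cone of Lemma \ref{lem:cauchy} with $x_1=\tilde x$, $t_1=\tilde t+\frac1{20}$ and $r=\frac1{20}$. On $\mathcal K(\tilde q)$, the function $t-|x'|$ exceeds its value at $\tilde q$ by at most $\frac1{10}$. Note that all derivatives of $U_*$ are bounded on $\{t-|x'|\le-\frac1{50}\}$.

If $\rho\ge\frac14$, then \eqref{gap} gives $t-|x'|\le-\frac18+C\epsilon$. So Lemma \ref{lem:cauchy}, applied to \eqref{wm} on $\mathcal K(q)$ with reference solution $U_*$, shows that $q\in\cD$.

If $\rho<\frac14$, consider $\tilde U=U(p(z)+2\rho\,\cdot)$ and $\tilde q=(q-p(z))/2\rho$. By \eqref{conv}, $\tilde U[-1]$ is $O(\epsilon)$-close to $U_*[-1]$ in $\cH^k$. We have $|\tilde x|\le\frac12$ and $-\frac12\le\tilde t\le\frac14$, so the base of $\mathcal K(\tilde q)$ lies in $B$. By \eqref{gap}, $\tilde t-|\tilde x'|\le-\frac14$. Lemma \ref{lem:cauchy} continues $\tilde U$ to $\mathcal K(\tilde q)$, and again $q\in\cD$. The constants in both cases are independent of $q$.

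\emph{Statement 4).} Let $\phi\in C_c^\infty(\R^m)$ have a unique global minimum, which is negative and nondegenerate. For small $\kappa,\theta>0$, take the data of $U_*(t-\theta\phi(\kappa z),x')$ at $t=-1$. At $\theta=0$ and $(T,X)=0$ we have $\partial_\theta\mb v^p=-\phi(\kappa Z+\kappa\zeta)\,\mb g_0$.

Let $\pi(\mb f)$ be the coefficient of $\mb g_0$ in $\mb P_1\mb f$. Differentiating $\mathcal G=0$ in $\theta$ gives
\[
T(Z)=\theta\,\phi_\kappa(\kappa Z)+O(\theta^2)\quad\text{in }C^2(\R^m),\qquad\phi_\kappa(Z')=\pi\big(\phi(Z'+\kappa\zeta)\,\mb g_0\big).
\]
As $\kappa\to0$, $\phi_\kappa\to\phi$ in $C^2(\R^m)$. Fix $\kappa$ small, and then $\theta$ small. Then $T$ has a unique global minimum, which is nondegenerate and lies strictly below $\liminf_{|Z|\to\infty}T$.

This property is open in $C^2(\R^m)$. The function $\mathcal G$, and hence $T$, depends continuously in $C^2$ on the data in $C^{k+3}$. Finally, $\{-1\le t\le\min T\}\setminus\Gamma\subset\Omega$. \qed

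\subsection{Proof of Theorem \ref{thm2}}
For large $R$, the formula $x=z+\sum_ix_i'\nu_i(z/R)$, with $z\in RM$ and $|x'|\le3\sqrt R$, defines tubular coordinates. Let $\chi$ be a smooth cutoff with $0\le\chi\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $\mb U_R$ be the data at $t=-1$ of
\[
U_*\big(t\,\chi(|x'|/\sqrt R),\ x'\big).
\]
For $|x'|\ge2\sqrt R$ this map equals the south pole, and we extend it by that value. Put $\epsilon'=\epsilon+R^{-1/2}$.

For $z_0\in RM$, use Euclidean coordinates with origin $z_0$ whose first $n$ axes are the vectors $\nu_i(z_0/R)$. Take a ball of radius $10$ centered on the normal fiber over $z_0$, with center in $|x'|\le2\sqrt R$. On this ball, the tubular and Euclidean coordinates $x'$ differ by $O(R^{-1/2})$ in $C^{k+3}$. For $|x'|\ge\sqrt R$, both $\mb U_R$ and $U_*[-1]$ are $O(R^{-1/2})$-close to the constant data. Hence on each ball of radius $10$ in $\R^d$, the data $U[-1]$ are $O(\epsilon')$-close in $C^{k+3}$ either to $U_*[-1]$, in such coordinates, or to the constant data.

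Fix $z_0$. Cut off the difference $U[-1]-U_*[-1]$ outside $B_9(z_0)$, and project back to the sphere and its tangent spaces. The resulting data satisfy the hypothesis of Theorem \ref{thm1}. By finite speed of propagation, statements 1)--3) hold for $U$ itself over $B_4(z_0)$, with a graph $\Gamma^{z_0}$.

These graphs agree on overlaps. Indeed, let $q\in\Gamma^{z_0}$ lie over $B_3(z_0)\cap B_3(z_1)$. Since $q\notin\cD$, statement 1) at $z_1$ gives $q'\in\Gamma^{z_1}$ with
\[
t(q)-t(q')\ge\tfrac12|x(q)-x(q')| .
\]
Both times are $O(\epsilon')$, so $q'$ is $O(\epsilon')$-close to $q$. In the same way there is $q''\in\Gamma^{z_0}$ with $t(q')-t(q'')\ge\frac12|x(q')-x(q'')|$. Adding, we get $t(q)-t(q'')\ge\frac12|x(q)-x(q'')|$. On $\Gamma^{z_0}$ the time is an $O(\epsilon')$-Lipschitz function of $x$, so $q=q''$. The two inequalities then force $q'=q$.

The pieces of $\Gamma^{z_0}$ over $B_3(z_0)$ therefore form one smooth spacelike submanifold $\Gamma$. It lies within $O(\epsilon')$ of $\{0\}\times RM$, with slope $O(\epsilon')$. It meets each normal fiber once and transversally, so it has the stated form.

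It remains to consider points $q\notin\Gamma$ with $t(q)\le\min T$. If $x(q)$ is within distance $2$ of $RM$, then $q\in\cD$ by statement 1) at the nearest point $z_0$. Otherwise $q\in\cD$ by Lemma \ref{lem:cauchy} on $\mathcal K(q)$, with $U_*$ or the constant map as reference solution. \qed

\section{Perturbed targets}\label{s7}

For a metric $g$, the equation in the chart is \eqref{chart} with $Q$ replaced by the Christoffel symbols $Q_g$. The corresponding nonlinearity in \eqref{sys} satisfies $\mb F_g-\mb F=O(\|g-g_0\|_{C^{k+3}})$, together with its first derivative, on bounded subsets of $\cH^k$. We measure the data in the chart, which changes $\epsilon$ only by a constant factor.

\subsection{Passing to the next scale}

\begin{lem}\label{lem:step}
There are $s_0\ge2$ and $C>0$ such that the following holds for all small $\epsilon$. Let $\|g-g_0\|_{C^{k+3}}\le\epsilon^2$, and let the data $\mb v(0)$ be smooth with $\|\mb v(0)-\mb v_*\|_k\le\epsilon$.
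\begin{enumerate}[1)]
\item The solution exists for $0\le s\le s_0+1$, and there $\|\mb v(s)-\mb v_*\|_k\le C\epsilon$.
\item There are $a\in\R^{n_*}$ and $c\in\R^{1+d}$ with $|a|+|c|\le C\epsilon$ and the following property. Put $A(q)=c+e^{-s_0}\Lambda_a^{-1}q$. Then $A(\{-1\}\times\overline B)\subset\cD$, and the data of $\tilde U=O_a^{-1}U\circ A$ at $t=-1$ satisfy $\|\tilde{\mb v}(0)-\mb v_*\|_k\le\epsilon$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\mb f=\mb v(0)-\mb v_*$. We have
\[
\mb F_g(\mb v)-\mb F(\mb v_*)-\mb L'(\mb v-\mb v_*)=O\big(\epsilon^2+\|\mb v-\mb v_*\|_k^2\big).
\]
Fix any $s_0$. For small $\epsilon$, Duhamel's formula and a continuity argument give statement 1) and
\begin{equation}\label{lin1}
\mb v(s)-\mb v_*=\mb S(s)\mb f+O_{s_0}(\epsilon^2),\qquad0\le s\le s_0+1 .
\end{equation}

For $c\in\R^{1+n}\times\{0\}$, let $\mb v_{a,c}(s)$ be the solution of \eqref{sys} given by $U_a(\cdot-c)$. The derivative of $(a,c)\mapsto\mb v_{a,c}(0)$ at the origin is an isomorphism onto $E_0\oplus E_1$. So there is $(a,c)=O(\epsilon)$ with $\mb v_{a,c}(0)-\mb v_*=(\mb P_0+\mb P_1)\mb f+O(\epsilon^2)$. Apply \eqref{lin1} to $\mb v_{a,c}$ as well, and subtract. By Proposition \ref{prop:lin},
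\[
\|\mb v(s_0-1)-\mb v_{a,c}(s_0-1)\|_k\le\theta:=C_1e^{-2\delta s_0}\epsilon+C_{s_0}\epsilon^2,
\]
where $C_1$ does not depend on $s_0$.

Dilate spacetime by $e^{s_0-1}$, so that this slice becomes $\{-1\}\times B$. If $e^{s_0}\epsilon$ is small, the dilated solution $u_a(\cdot-e^{s_0-1}c)$ has uniformly bounded derivatives on
\[
\mathcal K=\{-1\le t\le-\tfrac14,\ |x|\le1-t\}.
\]
The dilated image of the disc $A(\{-1\}\times\overline B)$ is within $O(e^{s_0}\epsilon)$ of $\{t=-1/e,\ |x|\le2/e\}$. It therefore lies in the interior of $\mathcal K$, and its slope is $O(\epsilon)$.

By Lemma \ref{lem:cauchy}, the solution exists on $\mathcal K$. On this disc, its difference from the reference solution is $O(\theta+\epsilon^2)$ in $L^2$, together with all spacetime derivatives of order at most $k+1$. Now $O_a^{-1}U_a(A(q)-c)=U_*(q)$, and $O_a^{-1}$ acts smoothly in the chart on the relevant bounded set. Hence
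\[
\|\tilde{\mb v}(0)-\mb v_*\|_k\le C_2(\theta+\epsilon^2),
\]
with $C_2$ independent of $s_0$. Choose $s_0$ so that $C_1C_2e^{-2\delta s_0}\le\frac12$, and then take $\epsilon$ small.
\end{proof}

\subsection{Proof of Theorem \ref{thm3}}
The map $\tilde U$ in Lemma \ref{lem:step} is a wave map into $(\Sp^n,O_a^*g)$. This metric is as close to $g_0$ as $g$ is, so the lemma can be iterated. We obtain affine maps $A_0,A_1,\dots$, their compositions $\Phi_j=A_0\circ\dots\circ A_{j-1}$, and rotations $O^{(j)}$. Each $U_j=O^{(j)}U\circ\Phi_j$ satisfies the hypotheses of the lemma. The linear part of $\Phi_j$ is $e^{-js_0}\Lambda^{(j)}$, where $\Lambda^{(j)}$ is a Lorentz transformation that preserves the time orientation and satisfies
\begin{equation}\label{drift}
\|\Lambda^{(j)}\|+\|(\Lambda^{(j)})^{-1}\|\le2(1+C\epsilon)^j .
\end{equation}
Each $A_j$ has Lipschitz constant at most $\frac12$, and $|A_j(0)|\le C\epsilon$. So $p=\lim_j\Phi_j(0)$ exists, and the points $p_j=\Phi_j^{-1}p$ satisfy $|p_j|\le2C\epsilon$.

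Let $q\in J^-(p)\setminus\{p\}$ with $t(q)\ge-1$, and put $q_j=\Phi_j^{-1}q\in J^-(p_j)$. Then $|q_j-p_j|\to\infty$, so $t(q_j)\to-\infty$. Let $j\ge0$ be the first index with $t(q_{j+1})<-1$. We have $q_j=A_j(q_{j+1})$, and $|x(q_i)|\le|t(q_i)|+O(\epsilon)$ for $i=j,j+1$. For small $\epsilon$ it follows that
\[
-1\le t(q_j)<-e^{-s_0-1},\qquad|x(q_j)|<2|t(q_j)| .
\]
By statement 1) of Lemma \ref{lem:step} applied to $U_j$, we get $q\in\cD$ and
\[
|\partial U_j(q_j)|\simeq1\simeq|q_j-p_j|,
\]
with constants independent of $j$. By \eqref{drift}, the quantities $e^{js_0}|q-p|$ and $e^{-js_0}|\partial U(q)|$ both lie between constant multiples of $(1+C\epsilon)^{-j}$ and $(1+C\epsilon)^j$. If $\epsilon$ is small in terms of $\eta$, this gives \eqref{rate} and $|p|\le\eta$. \qed

\appendix
\section{Stability on finite time intervals}

\begin{lem}\label{lem:cauchy}
Let $k>d/2+1$, $-1<t_1\le2$ and $\frac1{20}\le r\le5$. Put
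\[
\mathcal K=\{-1\le t\le t_1,\ |x-x_1|\le r+t_1-t\}.
\]
Let $w$ be a smooth solution on $\mathcal K$ of a system $\partial_t^2w-\Delta w=Q(w)(\partial^\mu w,\partial_\mu w)$ with smooth $Q$. Let $\mathcal N$ be the unit neighborhood of its range. There are $C,\theta_0>0$, depending only on $k$, the dimensions, and upper bounds for $\|w\|_{C^{k+2}(\mathcal K)}$ and $\|Q\|_{C^{k+1}(\mathcal N)}$, with the following property.

Suppose that smooth data differ from $w[-1]$ by at most $\theta\le\theta_0$ in $H^{k+1}\times H^k$ on the base of $\mathcal K$. Suppose also that $\tilde Q$ is smooth and $\|\tilde Q-Q\|_{C^{k+1}(\mathcal N)}\le\theta$. Then the corresponding solution $\tilde w$ exists and is smooth on $\mathcal K$. For every hyperplane $\Sigma$ of slope at most $\frac12$,
\[
\sum_{|\beta|\le k+1}\|\partial_{t,x}^\beta(\tilde w-w)\|_{L^2(\Sigma\cap\mathcal K)}\le C\theta .
\]
\end{lem}

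\begin{proof}
Put $h=\tilde w-w$, and let $N(t)$ be the $H^{k+1}\times H^k$ norm of $h[t]$ on the time slice of $\mathcal K$. These slices are balls with radii between $\frac1{20}$ and $8$, so the Sobolev constants are uniform.

As long as $N(t)$ is small, the product and composition estimates bound $(\partial_t^2-\Delta)h$ in $H^k$ by $C(\theta+N(t))$. The energy inequality and Gronwall's lemma give $N(t)\le C\theta$. For small $\theta_0$ this closes a continuity argument, and it proves existence and smoothness.

We use the equation to replace $\partial_t^2$. This gives the same $L^2$ bound on time slices for all spacetime derivatives of $h$ of order at most $k+1$, and for those of $(\partial_t^2-\Delta)h$ of order at most $k$.

Finally, apply the energy identity to $\partial^\beta_{t,x}h$, $|\beta|\le k$, on the part of $\mathcal K$ below $\Sigma$. The fluxes through the top and the lateral boundary are nonnegative. The flux through $\Sigma$ controls $\|\partial\,\partial^\beta h\|^2_{L^2(\Sigma\cap\mathcal K)}$. The function $h$ itself is bounded by Sobolev embedding.
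\end{proof}

\end{document}
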